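\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz-cd}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Seg}{Seg}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Cat}{\mathrm{Cat}}
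\newcommand{\sSet}{\mathrm{sSet}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\el}{\mathrm{el}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\simp}{\boldsymbol{\Delta}}
\newcommand{\bTheta}{\boldsymbol{\Theta}}
\newcommand{\bOmega}{\boldsymbol{\Omega}}

\title{Rigidity of Homotopy Categories via Wreath Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Passing from an $\infty$-category to its homotopy category discards all coherence data. We show that for some of the basic objects of homotopy-coherent algebra these data can be recovered. Let $\cD$ be the $\infty$-category of spaces, of presheaves on an ordinary category, of $(\infty,n)$-categories, or of Segal $\cO$-$\infty$-categories for a suitable algebraic pattern $\cO$. Then every equivalence between $h\cD$ and the homotopy category of a cocomplete $\infty$-category is induced by an equivalence of $\infty$-categories. The given equivalence is not assumed to respect any additional structure. For spaces this is an unstable counterpart of Schwede's rigidity theorem for the stable homotopy category.

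In the first part of the paper we prove that such an equivalence always preserves the homotopy types of mapping spaces. This holds for the Segal objects of every algebraic pattern whose Segal conditions are weakly contractible limits, and so also for $\infty$-operads. The proof uses wreath products as test objects, together with the Kan--Thurston theorem. In the second part we lift the equivalence, by writing every object as an epimorphic quotient of an object for which there is no coherence to check.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Homotopy-coherent algebra exists because the homotopy category $h\cD$ of an $\infty$-category $\cD$ forgets too much. A monoid in the homotopy category of spaces need not have a classifying space, and a diagram in $h\cD$ need not come from one in $\cD$. One remedy is to record the missing homotopies through Segal conditions. Chu and Haugseng \cite{CH} axiomatize these by means of an \emph{algebraic pattern}: an $\infty$-category $\cO$ with a factorization system of inert and active maps and a class of elementary objects. A \emph{Segal $\cO$-object} in an $\infty$-category $\mathcal{V}$ is a functor $X\colon\cO\to\mathcal{V}$ such that
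\[ X(O)\to\lim_{E\in\cO^{\el}_{O/}}X(E) \]
is an equivalence for all $O$, where the limit runs over the inert maps from $O$ to elementary objects. We write $\Seg_{\cO}(\mathcal{V})$ for the $\infty$-category of these. Taking $\mathcal{V}$ to be the $\infty$-category $\cS$ of spaces, one obtains in this way $\infty$-categories, $(\infty,n)$-categories, $\infty$-operads and much else.

Chu and Haugseng ask how canonical such a description is, and they prove that the free algebra monad of an extendable pattern determines a unique saturated pattern. Their answer takes the $\infty$-category of algebras as given, and so do the unicity theorems of To\"en \cite{Toen} and Barwick--Schommer-Pries \cite{BSP} for higher categories. We ask whether one can start with much less:

\begin{question}
Is an $\infty$-category of homotopy-coherent structures determined by its homotopy category?
\end{question}

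Some condition on the competitors is needed, since $h\cD$ is its own homotopy category. We only ask that they be \emph{cocomplete}, by which we mean locally small and admitting small colimits.

\begin{definition}
An $\infty$-category $\cD$ is \emph{rigid} if for every cocomplete $\infty$-category $\cC$ and every equivalence of categories $\Phi\colon h\cD\to h\cC$ there is an equivalence $\widetilde\Phi\colon\cD\to\cC$ with $h\widetilde\Phi\cong\Phi$.
\end{definition}

In the stable setting there are theorems in both directions. Schwede \cite{Schwede} proved that a stable model category whose homotopy category is triangulated equivalent to that of spectra is Quillen equivalent to spectra. On the other hand, modules over Morava $K$-theory have the same homotopy category as differential graded modules over a graded field, although the mapping spaces differ. In the unstable setting there is less to work with: the category $h\cS$ does not come with an addition, a suspension functor or a class of triangles.

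Let us call a pattern $\cO$ \emph{contractible} if all the $\infty$-categories $\cO^{\el}_{O/}$ are weakly contractible. Our main result is the following.

\begin{theorem}\label{thm:main}
The following $\infty$-categories are rigid:
\begin{enumerate}[(i)]
\item the $\infty$-category $\cS$ of spaces, and more generally $\Fun(\mathbf{C},\cS)$ for any small ordinary category $\mathbf{C}$;
\item the $\infty$-category $\Cat_{(\infty,n)}$ of $(\infty,n)$-categories, for every $n\geq1$;
\item the $\infty$-category $\Seg_{\cO}(\Cat_\infty)$, for every contractible pattern $\cO$ on an ordinary category such that the functors $\Map_{\cO}(O,-)$ are Segal $\cO$-spaces.
\end{enumerate}
\end{theorem}

Part (i) includes genuine $G$-spaces for any discrete group $G$. The last hypothesis in (iii) holds for saturated patterns, so (iii) includes double $\infty$-categories and their $n$-fold and dendroidal analogues. As consequences, every self-equivalence of $h\cS$ is isomorphic to the identity, and every combinatorial model category whose homotopy category is equivalent to $h\cS$ is Quillen equivalent to simplicial sets (Corollaries~\ref{cor:aut} and~\ref{cor:model}).

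The main step is to recover the mapping spaces, and this works in greater generality:

\begin{theorem}\label{thm:intromaps}
Let $\cD$ be $\Seg_{\cO}(\cS)$ or $\Seg_{\cO}(\Cat_\infty)$ for any contractible pattern $\cO$, or the $\infty$-category of $(\infty,n)$-categories or of $\infty$-operads. If $\cC$ is cocomplete and $\Phi\colon h\cD\to h\cC$ is an equivalence, then there are isomorphisms
\[ \Map_{\cD}(A,X)\cong\Map_{\cC}(\Phi A,\Phi X) \]
in $h\cS$, natural in $A,X\in h\cD$, that induce $\Phi$ on $\pi_0$.
\end{theorem}

We prove Theorem~\ref{thm:intromaps} in \S\ref{sec:maps} and Theorem~\ref{thm:main} in \S\ref{sec:pres}. We do not know whether $\Phi$ lifts in all the cases of Theorem~\ref{thm:intromaps}, for instance for $\infty$-operads. Patterns whose Segal conditions are products, such as those for monoids, are not covered by our method.

Here is the idea for $\cD=\cS$. Through $\Phi$, the functor $\Map_{\cC}(\Phi(*),-)$ becomes an endofunctor $R$ of $h\cS$ with a left adjoint $L$, and we must show that $R$ is the identity. For a group $G$, consider the wreath product
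\[ Y^G\to (Y^G)_{hG}\to BG. \]
The fact that the first map is a $G$-covering can be partly expressed in terms of \emph{unpointed} homotopy classes, and this part is preserved by $R$. It forces $\pi_1RBG$ to act on $(RY)^G$ by permuting the factors, which gives a map $d\colon RBG\to BG$. Given a section of $d$, Shapiro's lemma shows that $LBG$ has a contractible $G$-covering. Applying this to tori, one dimension at a time, proves that $d$ is an equivalence. The Kan--Thurston theorem then takes us from aspherical spaces to all spaces. No computation of homotopy groups of spheres is involved.

\subsection{Overview}
In \S\ref{sec:closed} we describe the class of $\infty$-categories we work with and their wreath products. In \S\ref{sec:KT} we prove a version of the Kan--Thurston theorem and deduce that aspherical spaces are dense in $h\cS$. We construct the map $d$ in \S\ref{sec:mon}, and show in \S\ref{sec:maps} that it is an equivalence. In \S\ref{sec:lift} we give a criterion for rigidity, which we verify in \S\ref{sec:pres}.

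\subsection{Related Work}
Schwede's theorem has analogues for the $K$-local stable category at the prime $2$, due to Roitzheim \cite{Roitzheim}, and for equivariant spectra, due to Patchkoria \cite{Patchkoria}. Exotic models exist in chromatic homotopy theory at large primes \cite{Pstragowski}. The rigidity theorems just mentioned assume an exact equivalence of triangulated categories and rest on calculations with Toda brackets.

Hovey \cite{Hovey} showed that the homotopy category of a model category is a module over $h\cS$. If $\Phi$ is assumed to respect this action, rigidity of $\cS$ follows formally from its universal property; the content of Theorem~\ref{thm:intromaps} is that the mapping spaces are preserved without such an assumption. We are not aware of an earlier unstable rigidity theorem for plain equivalences of categories.

That homotopy types can be encoded by groups is the theorem of Kan and Thurston \cite{KT}; see also \cite{BDH}. Our construction in \S\ref{sec:KT} follows Maunder \cite{Maunder}, with one additional step to kill centralizers. Arlin and Christensen \cite{AC} proved that no \emph{set} of spaces detects isomorphisms in $h\cS$, so it is essential that Corollary~\ref{cor:dense} involves a proper class. The presentations in \S\ref{sec:pres} use Thomason's description of homotopy colimits by Grothendieck constructions \cite{Thomason}, and are in the spirit of the presentation of $\infty$-categories by relative posets due to Barwick and Kan \cite{BK}.

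\section{Closed Subcategories and Wreath Products}\label{sec:closed}

In this section we isolate the property of contractible patterns that we need, and record two facts about maps into wreath products. We write $[X,Y]$ for sets of morphisms in homotopy categories; these are always \emph{unpointed} homotopy classes.

\begin{definition}
Let $\cO$ be a small $\infty$-category. A full subcategory $\cD\subseteq\Fun(\cO,\cS)$ is \emph{closed} if it is closed under small limits and under colimits indexed by spaces.
\end{definition}

\begin{notation}
We regard a space $K$ as a constant functor on $\cO$. A closed subcategory $\cD$ contains these, and the tensor of $A\in\cD$ with $K$ is $A\times K$. We write $|W|$ for the colimit of $W\colon\cO\to\cS$, so that $\Map(W,K)\simeq\Map(|W|,K)$, and we call $W$ \emph{connected} if $|W|$ is nonempty and connected. Every $W\in\cD$ is a coproduct of connected objects of $\cD$, namely the fibres of $W\to\pi_0|W|$. A map from a connected object to $W$ factors through exactly one of these \emph{components}.
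\end{notation}

\begin{lemma}\label{lem:closed}
Suppose $\cD\subseteq\Fun(\cO,\cS)$ consists of the objects that are local for a class of maps $W\to W'$ with $|W|$ and $|W'|$ contractible. Then $\cD$ is closed.
\end{lemma}
\begin{proof}
Local objects are closed under limits. If $X=\colim_{b\in B}X_b$ for a space $B$, then $X\to B$ has fibres $X_b$. When $|W|$ is contractible, the map $\Map(W,X)\to\Map(W,B)\simeq B$ therefore has fibres $\Map(W,X_b)$. Hence $X$ is local if every $X_b$ is.
\end{proof}

\begin{examples}\label{ex:closed}\
\begin{enumerate}[(i)]
\item The Segal condition at $O\in\cO$ is locality for a map $W\to\Map_{\cO}(O,-)$, where $|W|$ is the classifying space of $\cO^{\el}_{O/}$. So $\Seg_{\cO}(\cS)$ is closed when $\cO$ is contractible. This applies to the patterns $\simp^{n,\op,\natural}$, $\bTheta_n^{\op,\natural}$ and $\bOmega^{\op,\natural}$ of \cite[\S3]{CH}.
\item Regard $\Cat_\infty$ as the $\infty$-category of complete Segal spaces. The Segal and completeness conditions are locality for maps between weakly contractible simplicial sets. So $\Seg_{\cO}(\Cat_\infty)$ is closed in $\Fun(\cO\times\simp^{\op},\cS)$ when $\cO$ is contractible.
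\item For the same reason $\Cat_{(\infty,n)}$, regarded as the $\infty$-category of $n$-fold complete Segal spaces, is closed in $\Fun(\simp^{n,\op},\cS)$. Likewise $\infty$-operads, regarded as complete dendroidal Segal spaces, form a closed subcategory of $\Fun(\bOmega^{\op},\cS)$.
\end{enumerate}
\end{examples}

\begin{definition}
Let $\cD$ be closed, $G$ a group, $\Lambda$ a $G$-set and $Y\in\cD$. The group $G$ acts on $Y^\Lambda$ by permuting the factors, and the \emph{wreath product} is $Y\wr_\Lambda G:=(Y^\Lambda)_{hG}$. It sits in a fibre sequence
\[ Y^\Lambda\xrightarrow{i}Y\wr_\Lambda G\xrightarrow{p}BG \]
in $\cD$. The diagonal of $Y$ induces a map $\Delta\colon Y\times BG\to Y\wr_\Lambda G$ over $BG$. When $\Lambda=G$ we write $Y\wr G$.
\end{definition}

\begin{lemma}\label{lem:wreath}
Let $W$ be an object of $\cD$.
\begin{enumerate}[(i)]
\item If $W$ is connected, then $i$ induces a bijection from $[W,Y^\Lambda]/G$ to the set of classes in $[W,Y\wr_\Lambda G]$ whose composite with $p$ is null.
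\item Let $f\colon W\to BG$ be a map with fibre $\widetilde W$. Then lifts of $f$ to $Y\wr G$ correspond to maps $\widetilde W\to Y$, and the lift $\Delta\circ(w,f)$ corresponds to the composite of $\widetilde W\to W$ with $w\colon W\to Y$. If two lifts agree in $[W,Y\wr G]$, then the corresponding classes in $[\widetilde W,Y]$ differ by an automorphism of $\widetilde W$ over $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), the null component of $\Map(W,BG)$ is $BG$, and the part of $\Map(W,Y\wr_\Lambda G)$ lying over it is $\Map(W,Y^\Lambda)_{hG}$. For (ii), lifts of $f$ are $G$-equivariant maps from $\widetilde W$ to the coinduced object $Y^G$. A homotopy between two lifts covers a self-homotopy of $f$, and this induces an automorphism of $\widetilde W$ over $W$.
\end{proof}

\section{Aspherical Spaces}\label{sec:KT}

In this section we show that every space is functorially an epimorphic quotient of an aspherical one. Here \emph{aspherical} means $1$-truncated, and not necessarily connected.

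A map $e\colon X\to X'$ in an $\infty$-category is an \emph{epimorphism} if $\Map(X',Y)\to\Map(X,Y)$ is an inclusion of path components for every $Y$. Epimorphisms are closed under composition, pushouts and colimits, are preserved by left adjoints, and are epimorphisms in the homotopy category. In $\cS$ they are precisely the acyclic maps \cite[Theorem 2.1]{Raptis}. If $e$ is acyclic, a map out of $X$ factors through $e$ if and only if it kills the kernel of $\pi_1(e)$ at every base point \cite{HH}.

\begin{proposition}\label{prop:KT}
There is a functor $T\colon\sSet\to\cS$ with a natural map $e\colon TK\to|K|$ to the geometric realization such that:
\begin{enumerate}[(i)]
\item $e$ is an epimorphism and $TK$ is aspherical;
\item for every simplicial map $f\colon K\to K'$, the component of $Tf$ in $\Map(TK,TK')$ is contractible.
\end{enumerate}
\end{proposition}
\begin{proof}
Call a semisimplicial set \emph{regular} if each simplex has pairwise distinct vertices. Forgetting degeneracies and taking the barycentric subdivision gives a functor from $\sSet$ to regular semisimplicial sets that preserves realizations up to natural equivalence. It is therefore enough to define $T$ on regular semisimplicial sets.

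We first construct a diagram of spaces $T^\bullet$ indexed by the semisimplex category, and put $T_0K:=\colim_{\Delta^n\to K}T^n$. Take $T^0=T^1=*$. For $n\geq2$, the space $T_0\partial\Delta^n$ is determined by the previous choices, and we will see that it is connected and aspherical. Every group embeds in an acyclic group \cite{KT,BDH}. So we can choose a $\pi_1$-injective map $T_0\partial\Delta^n\to T^n$ to the classifying space of an acyclic group, and this map extends the diagram to degree $n$. The map $T_0K\to|K|$ is a colimit of the epimorphisms $T^n\to*$, and so is an epimorphism. In particular $T_0\partial\Delta^n$ is connected.

We claim that for an inclusion $K\subseteq K'$ of regular semisimplicial sets of dimension $\leq n$, the map $T_0K\to T_0K'$ is a $\pi_1$-injective map of aspherical spaces. We use that a pushout of aspherical spaces along $\pi_1$-injective maps is aspherical, with $\pi_1$-injective structure maps \cite[Theorem 1B.11]{Hatcher}. Let $S\subseteq S'$ be the $(n-1)$-skeleta. By regularity, the boundary of each $n$-simplex embeds in the $(n-1)$-skeleton. So by induction on $n$, each of the following is a pushout along $\pi_1$-injective maps: the space $T_0K$, obtained from $T_0S$ by attaching copies of $T^n$; the space $T_0(K\cup S')=T_0K\amalg_{T_0S}T_0S'$; and the space $T_0K'$, obtained from $T_0(K\cup S')$ by attaching further copies of $T^n$. This proves the claim. Passing to the colimit over skeleta, $T_0K$ is aspherical for every regular $K$.

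Now let $H$ be a nontrivial acyclic group with trivial centre, such as the group of all permutations of $\mathbb{N}$ \cite{dlHM}. Define $TK$ by wedging a copy $BH_v$ of $BH$ onto $T_0K$ at each vertex $v$ of $K$. Collapsing these copies is an epimorphism $TK\to T_0K$, so (i) holds. The component of $Tf$ in $\Map(TK,TK')$ is a product, over the components of $TK$, of the classifying spaces of the centralizers of the images of the fundamental groups. Each such image contains a free factor $H_{f(v)}$. The centralizer of a nontrivial free factor is its centre, so (ii) holds.
\end{proof}

\begin{corollary}\label{cor:dense}
Let $Z$ and $Z'$ be spaces. Every family of maps $\alpha\colon[K,Z]\to[K,Z']$, defined for aspherical $K$ and natural in $K\in h\cS$, is induced by a unique class $f\in[Z,Z']$.
\end{corollary}
\begin{proof}
Represent $Z$ by a Kan complex, and consider $e_Z\colon TZ\to Z$. If $u\colon S^1\to TZ$ is such that $e_Zu$ factors through a point, then by naturality so does $\alpha(e_Z)u$. Hence $\alpha(e_Z)=fe_Z$ for a unique $f$. Any class $u\colon K\to Z$ with $K$ aspherical is represented by a simplicial map, so $ue_K=e_Z\circ Tu$. It follows that $\alpha(u)e_K=\alpha(e_Z)\circ Tu=fue_K$. Since $e_K$ is an epimorphism, $\alpha(u)=fu$.
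\end{proof}

\section{Monodromy}\label{sec:mon}

Our goal in this section is to extract a comparison map for the mapping spaces into $BG$ from the homotopy category alone.

\begin{notation}
In this section and the next two we fix a closed subcategory $\cD\subseteq\Fun(\cO,\cS)$, a cocomplete $\infty$-category $\cC$, and an equivalence $\Phi\colon h\cD\to h\cC$. We use $\Phi$ to identify the two homotopy categories. For $A\in\cD$ we have the functors
\[ L_AK:=A\otimes K,\qquad R_AX:=\Map_{\cC}(A,X), \]
where $\otimes$ is the tensor \emph{in $\cC$}. They form an adjunction
\[ L_A\colon h\cS\rightleftarrows h\cD\colon R_A, \]
with $L_A(*)=A$ and $\pi_0R_AX=[A,X]$. In particular $R_A$ preserves products. We often drop the subscript $A$. We write $r\colon LK\to A$ for the map induced by $K\to*$, and $\varphi^\flat\colon LK\to X$ for the adjoint of $\varphi\colon K\to RX$. The component of $RX$ at $x\in[A,X]$ is denoted $(RX)_x$, and the null component of $RBG$ is denoted $(RBG)_0$. Products, wreath products and connectedness of objects always refer to $\cD$.
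\end{notation}

\begin{lemma}\label{lem:conn}
If $A$ is connected, then $LK$ is connected for every connected space $K$.
\end{lemma}
\begin{proof}
Let $\mathbf{2}$ be the constant object $\{0,1\}$. Then $R\mathbf{2}$ has two components. The meet operation of $\mathbf{2}$ satisfies $x\wedge0=0=0\wedge x$ and $x\wedge x=x$. For $n\geq1$ it induces a homomorphism
\[ \pi_n(R\mathbf{2})_0\times\pi_n(R\mathbf{2})_0\to\pi_n(R\mathbf{2})_0 \]
that is trivial on both factors and bijective on the diagonal. So $(R\mathbf{2})_0$ is contractible, and by symmetry so is the other component. Hence $[LK,\mathbf{2}]=[K,R\mathbf{2}]$ has exactly two elements.
\end{proof}

The functor $\pi_0\colon h\cS\to h\cS$ is adjoint to itself, so the adjunction alone does not prevent $R$ from having discrete values. We exclude this using pushouts in $\cC$. Let $F$ be the free group on two generators $a$ and $b$.

\begin{lemma}\label{lem:nondeg}
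For any map $A'\to A$ between connected objects, the homomorphism $\pi_1(R_ABF)_0\to\pi_1(R_{A'}BF)_0$ is nontrivial. In particular, $(R_ABF)_0$ is not contractible.
\end{lemma}
\begin{proof}
Let $P$ be the pushout in $\cC$ of $A\times S^1\leftarrow A\to A\times S^1$, and define $P'$ in the same way from $A'$. Choosing homotopies, we get a map of spans in $\cC$, and so a map $P'\to P$. Choose $u\colon P\to BF$ whose restrictions to the two copies of $A\times S^1$ are the projections to $S^1$ followed by $a$ and $b$, respectively. Define endomorphisms of $F$ by
\[ \alpha(a)=\alpha(b)=a,\qquad \beta(a)=a,\quad\beta(b)=bab^{-1}. \]
Then $\alpha u$ and $\beta u$ have homotopic restrictions to both copies of $A\times S^1$. They are therefore obtained by gluing the same two maps along homotopies that differ by some $\delta\in\pi_1(R_ABF)_0$. If $\delta$ had trivial image in $\pi_1(R_{A'}BF)_0$, the restrictions of $\alpha u$ and $\beta u$ to $P'$ would be homotopic.

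The two copies of $A'\times S^1$ map to the same component $P'_0$ of $P'$. The image of $\pi_1|P'_0|$ under $u$ contains conjugates of $a$ and of $b$. It is thus a noncyclic subgroup of $F$, and hence nonabelian. Since $\beta$ is injective and $\alpha$ has abelian image, $\alpha u$ and $\beta u$ are not homotopic on $P'_0$.
\end{proof}

\begin{notation}
A \emph{test datum} consists of a connected object $A$, a group $G$, a faithful $G$-set $\Lambda$, an object $Y$, and a family $y=(y_\lambda)\in[A,Y]^\Lambda$ such that none of the spaces $(RY)_{y_\lambda}$ is contractible. Given a test datum, we put
\[ V:=\prod_{\lambda\in\Lambda}(RY)_{y_\lambda},\qquad E:=R(Y\wr_\Lambda G)_{iy}, \]
so that $Ri$ and $Rp$ give maps of connected spaces
\[ V\to E\to(RBG)_0. \]
We choose one base point in each component of $RY$. The stabilizer $G_y\subseteq G$ of $y$ then acts on $\pi_*V=\prod_\lambda\pi_*(RY)_{y_\lambda}$ by permuting the factors. Here and below $\pi_*$ means the groups $\pi_n$ with $n\geq1$.
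\end{notation}

\begin{lemma}\label{lem:type}
For any test datum, the following hold.
\begin{enumerate}[(i)]
\item The map $\pi_*V\to\pi_*E$ is injective, and its image is the kernel of $\pi_*E\to\pi_*(RBG)_0$.
\item For every $\gamma\in\pi_1E$ there are a unique $t(\gamma)\in G_y$ and some $v\in\pi_1V$ such that $\gamma\cdot x=v\cdot(t(\gamma)x)$ for all $x\in\pi_*V$.
\item The map $t\colon\pi_1E\to G_y$ is a surjective homomorphism that is trivial on $\pi_1V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K$ be a connected space. By Lemma~\ref{lem:conn} we can apply Lemma~\ref{lem:wreath}(i) to $LK$ and to $A$. By adjunction, it follows that
\begin{equation}\label{eq:orbits}
[K,V]/G_y\to[K,E]
\end{equation}
is a bijection onto the set of classes that become null in $(RBG)_0$.

Taking $K=S^n$ shows that $\pi_nV\to\pi_nE$ has trivial kernel, because the null class is fixed by $G_y$. The image is contained in the kernel $N$ of $\pi_nE\to\pi_n(RBG)_0$. Now let $K$ be a wedge of $n$-spheres indexed by the elements of $N$. The tautological map $K\to E$ factors through $V$ up to free homotopy. So there is a single $\gamma\in\pi_1E$ such that $\gamma\cdot N$ is contained in the image of $\pi_nV$. As $\gamma\cdot N=N$, this proves (i).

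By (i), the group $\pi_1E$ acts on $\pi_*V$. Let $K$ be a wedge of spheres indexed by all the elements $x$ of all the groups $\pi_nV$. The two pointed maps $K\to V$ given by $x$ and by $\gamma\cdot x$ become freely homotopic in $E$. By the injectivity of \eqref{eq:orbits}, they differ by an element $g\in G_y$ and a free homotopy in $V$. This means that $\gamma\cdot x=v\cdot(gx)$ for all $x$, for one element $v\in\pi_1V$. The action of $v$ preserves each factor of $\pi_*V$, so $\gamma$ carries the factor indexed by $\lambda$ onto the factor indexed by $g\lambda$. The factors are nontrivial and $\Lambda$ is faithful, so this determines $g$. This proves (ii), and shows that $t$ is a homomorphism that is trivial on $\pi_1V$.

Finally, $ig=i$ in $h\cD$ for every $g\in G$. So for $g\in G_y$ the maps $Ri\circ g$ and $Ri$ are freely homotopic on $V$, and the track of the base point gives an element $\gamma$ with $t(\gamma)=g$.
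\end{proof}

We call $t(\gamma)$ the \emph{type} of $\gamma$. Changing the base point or the representative of $Ri$ changes $t$ by a conjugation, so $t$ is a well-defined class in $[E,BG]$.

\begin{lemma}\label{lem:compat}
Consider two test data $(A,G,\Lambda,Y,y)$ and $(A',G',\Lambda',Y',y')$. Suppose given maps $A'\to A$ and $Y\to Y'$, a homomorphism $f\colon G\to G'$, and a $G$-equivariant inclusion $\Lambda'\subseteq\Lambda$, which together carry $y$ to $y'$. Suppose that each induced map
\[ (R_AY)_{y_\lambda}\to(R_{A'}Y')_{y'_\lambda},\qquad\lambda\in\Lambda', \]
is nontrivial on $\pi_*$. Then the induced map $\tau\colon E\to E'$ satisfies $t'\tau=Bf\circ t$ in $[E,BG']$.
\end{lemma}
\begin{proof}
The map $\tau$ is compatible up to homotopy with the map $V\to V'$ that projects to the factors indexed by $\Lambda'$ and then acts factorwise. After changing $t'$ by a conjugation, we may assume that this compatibility holds on homotopy groups. For $\lambda\in\Lambda'$, choose $x$ in the $\lambda$th factor of $\pi_*V$ with $\tau x$ nontrivial. For $\gamma\in\pi_1E$, the nontrivial element $\tau\gamma\cdot\tau x=\tau(\gamma\cdot x)$ lies both in the factor indexed by $t'(\tau\gamma)\lambda$ and in the factor indexed by $f(t(\gamma))\lambda$. These indices therefore agree for every $\lambda$, and $\Lambda'$ is a faithful $G'$-set.
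\end{proof}

\begin{proposition}\label{prop:d}
For every connected $A$ and every group $G$ there is a class
\[ d\colon(R_ABG)_0\to BG \]
with the following properties:
\begin{enumerate}[(i)]
\item $d$ is surjective on $\pi_1$;
\item if $\Lambda=G$, $Y=Z\times BF$ for some $Z\in\cD$, and each $y_\lambda$ is null in the second coordinate, then these form a test datum, and $t=d\circ Rp$;
\item $d$ is natural in $A\in h\cD$ and in $BG\in h\cS$.
\end{enumerate}
\end{proposition}
\begin{proof}
First take $Y=BF$, with every $y_\lambda$ null and $\Lambda$ any faithful $G$-set. This is a test datum by Lemma~\ref{lem:nondeg}. The diagonal $\Delta$ gives a section of $E\to(RBG)_0$. By Lemma~\ref{lem:type}, we then have $\pi_1E/\pi_1V\cong\pi_1(RBG)_0$, and $t$ factors uniquely as $d_\Lambda\circ Rp$ with $d_\Lambda$ surjective on $\pi_1$. We define $d$ to be $d_\Lambda$ for $\Lambda=G$.

Property (ii) follows from Lemmas~\ref{lem:nondeg} and~\ref{lem:compat}, applied to the projection $Y\to BF$. Naturality in $A$ follows from the same two lemmas. Given $f\colon G\to G'$, let $\Lambda=G\amalg G'$, regarded as a $G$-set. Lemma~\ref{lem:compat} for the two inclusions into $\Lambda$ gives $d=d_\Lambda$ and $d\circ R(Bf)=Bf\circ d_\Lambda$. This is naturality in $BG$.
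\end{proof}

\section{Recovering Mapping Spaces}\label{sec:maps}

In this section we prove the following result, which by Examples~\ref{ex:closed} contains Theorem~\ref{thm:intromaps}.

\begin{theorem}\label{thm:maps}
There are isomorphisms $\Map_{\cD}(A,X)\cong\Map_{\cC}(\Phi A,\Phi X)$ in $h\cS$, natural in $A,X\in h\cD$, that induce $\Phi$ on $\pi_0$.
\end{theorem}

The key point is that any section of $d$ identifies the two tensors with $BG$:

\begin{proposition}\label{prop:key}
Let $A$ be connected, and let $\varphi\colon BG\to(RBG)_0$ be a map such that $d\varphi$ is an equivalence. Then
\[ (r,\varphi^\flat)\colon LBG\to A\times BG \]
is an equivalence.
\end{proposition}
\begin{proof}
Let $Z$ be the fibre in $\cD$ of $\varphi^\flat\colon LBG\to BG$, and let $\tilde r\colon Z\to A$ be the restriction of $r$. It suffices to show that $\tilde r$ is an equivalence. The map $A\to LBG$ given by the base point is a section of $r$, and its composite with $\varphi^\flat$ is null. It therefore lifts to a section of $\tilde r$. It remains to find a left inverse.

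Put $Y:=Z\times BF$, and let $u\colon Z\to Y$ be the identity in the first coordinate and null in the second. By Lemma~\ref{lem:wreath}(ii), $u$ corresponds to a lift $LBG\to Y\wr G$ of $\varphi^\flat$. Its adjoint is a map $\psi\colon BG\to R(Y\wr G)$ with $Rp\circ\psi=\varphi$. This lands in the component $E$ determined by some family $y\in[A,Y]^G$ whose members are null in the second coordinate. By Proposition~\ref{prop:d}(ii) we have a test datum, and $t\psi=d\varphi$ is an isomorphism on $\pi_1$. Since $t$ takes values in $G_y$, we get $G_y=G$. So $y$ is the constant family at a single class $y_1\in[A,Y]$.

It follows that $\Delta$ gives a section $\sigma$ of $E\to(RBG)_0$. By Lemma~\ref{lem:type}(i), the homotopy fibre of this map is then $V=((RY)_{y_1})^G$. Pulling back along $\varphi$ gives a fibration over $BG$ with fibre $V$, that is, a coherent action of $G$ on $V$. Both $\psi$ and $\sigma\varphi$ determine sections of this fibration.

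We claim that the space $V^{hG}$ of sections is connected. Using the section $\psi$ to provide a base point, $g\in G$ acts on $\pi_*V$ as an element of $\pi_1E$ of type $t\psi(g)$. So it acts by the permutation $t\psi(g)$ of the factors, followed by an automorphism of each factor. The projection of $V$ to one factor is adjoint to an equivariant map
\[ V\to\Map(G,(RY)_{y_1}),\qquad x\mapsto\bigl(\mathrm{pr}_1(gx)\bigr)_{g\in G}, \]
to a coinduced $G$-space. As $t\psi$ is bijective, this map is an isomorphism on homotopy groups. Thus $V^{hG}\simeq(RY)_{y_1}$, which proves the claim.

We conclude that $\psi=\sigma\varphi$ in $h\cS$. The adjoint of $\sigma\varphi$ is $\Delta\circ(y_1r,\varphi^\flat)$. By Lemma~\ref{lem:wreath}(ii), $u$ agrees with $y_1\tilde r$ up to an automorphism of $Z$ over $LBG$. Such automorphisms do not change $\tilde r$, so $u=y_1\tilde r$. The first coordinate of $y_1$ is therefore a left inverse of $\tilde r$.
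\end{proof}

\begin{proposition}\label{prop:dequiv}
The map $d\colon(RBG)_0\to BG$ is an equivalence for every connected $A$ and every group $G$.
\end{proposition}
\begin{proof}
We show by induction on $n\geq1$ that, for all $G$, the map $d$ is bijective on $\pi_j$ for $j<n$ and surjective on $\pi_n$. For $n=1$ this is Proposition~\ref{prop:d}(i). Assume it holds for $n$. Since $\pi_{n+1}BG=0$, we only have to show that $d$ is injective on $\pi_n$.

The torus $\mathbb{T}=B\mathbb{Z}^n$ has dimension $n$, so by the inductive hypothesis there is a map $\varphi\colon\mathbb{T}\to(R\mathbb{T})_0$ with $d\varphi=\id$. By Proposition~\ref{prop:key} we can identify $L\mathbb{T}$ with $A\times\mathbb{T}$, and $\varphi^\flat$ with the projection. Now consider any map $\chi\colon\mathbb{T}\to(RBG)_0$. Its adjoint $A\times\mathbb{T}\to BG$ is null on $A$. Since $\pi_1|A\times\mathbb{T}|=\pi_1|A|\times\mathbb{Z}^n$, this adjoint has the form $Bf\circ\varphi^\flat$ for a homomorphism $f\colon\mathbb{Z}^n\to G$. So $\chi=R(Bf)\circ\varphi$, and $d\chi=Bf$ by naturality. In particular, if $d\chi$ is null then so is $\chi$.

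Let $x\in\pi_n(RBG)_0$ lie in the kernel of $d$, and let $\chi$ be the composite of $x$ with a map $\mathbb{T}\to S^n$ of degree one. Then $\chi$ is null. For $n=1$ this says that $x$ is trivial. For $n\geq2$, the universal cover of $(RBG)_0$ is $(n-1)$-connected. The lift of $\chi$ to this cover is null and takes the fundamental class of $\mathbb{T}$ to the Hurewicz image of $x$. Hence $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
Let $A$ be connected. By Proposition~\ref{prop:dequiv} we can apply Proposition~\ref{prop:key} to $\varphi=d^{-1}$. This gives isomorphisms
\[ A\otimes K\to A\times K \]
in $h\cD$ for $K=BG$. They are natural in $A$ and $K$ by Proposition~\ref{prop:d}(iii), and are the identity for $K=*$. Both sides preserve coproducts in each variable, and every map takes components to components. So these isomorphisms extend naturally to all $A$ and all aspherical $K$. For such $K$ we obtain bijections
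\[ [K,\Map_{\cD}(A,X)]=[A\times K,X]\cong[A\otimes K,X]=[K,\Map_{\cC}(A,X)], \]
natural in all three variables. The theorem now follows from Corollary~\ref{cor:dense}.
\end{proof}

\begin{corollary}\label{cor:transport}
Let $f\colon A\to X$ be a map in $\cD$.
\begin{enumerate}[(i)]
\item If the component of $f$ in $\Map_{\cD}(A,X)$ is contractible, then so is the component of $\Phi f$ in $\Map_{\cC}(\Phi A,\Phi X)$.
\item If $f$ is an epimorphism in $\cD$, then $\Phi f$ is an epimorphism in $\cC$.
\end{enumerate}
\end{corollary}
\begin{proof}
Being contractible, and being an inclusion of path components, are properties of objects and maps that are invariant under isomorphism in $h\cS$.
\end{proof}

\section{Lifting Equivalences}\label{sec:lift}

Corollary~\ref{cor:transport} lets us move two kinds of diagrams from $\cD$ to $\cC$ without meeting any obstruction: those whose maps lie in contractible components, and epimorphic quotients of these. In this section we show that $\cD$ is rigid if it has enough such diagrams.

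\begin{definition}
A \emph{strict presentation} of $\cD$ consists of an ordinary category $\cM$, functors $T,q\colon\cM\to\cD$, and a natural transformation $e\colon T\to q$ such that:
\begin{enumerate}[(1)]
\item $q$ exhibits $\cD$ as the localization of $\cM$ at the maps that $q$ inverts;
\item every component $e_m\colon Tm\to qm$ is an epimorphism;
\item for every $f\colon m\to m'$ in $\cM$, the component of $Tf$ in $\Map_{\cD}(Tm,Tm')$ is contractible.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:lift}
A closed subcategory $\cD$ that has a strict presentation is rigid.
\end{theorem}

A functor that is an equivalence on homotopy categories need not be an equivalence in general, so we need the following observation.

\begin{lemma}\label{lem:ff}
Any functor $\widetilde\Phi\colon\cD\to\cC$ with $h\widetilde\Phi\cong\Phi$ is an equivalence.
\end{lemma}
\begin{proof}
The functor $\widetilde\Phi$ is essentially surjective and preserves coproducts. So it suffices to show that, for connected $A$, the natural transformation
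\[ \tau\colon\Map_{\cD}(A,-)\to\Map_{\cC}(\widetilde\Phi A,\widetilde\Phi(-)) \]
is an equivalence. Its target is a functor $\cD\to\cS$ that lifts $R_A$, and we denote it by $R$ as well. By Corollary~\ref{cor:dense} it is enough to check that $\tau$ induces bijections on $[BG,-]$ for all groups $G$. Let $\varphi$ be the composite
\[ BG\to\Map_{\cD}(A,BG)\xrightarrow{\tau}RBG, \]
where the first map is the inclusion of the constant maps. Under the adjunctions, $[BG,\tau]$ is precomposition with $(r,\varphi^\flat)\colon LBG\to A\times BG$. By Proposition~\ref{prop:key}, it is thus enough to prove that $d\varphi=\id$.

Take the test datum with $Y=BF$, $\Lambda=G$ and $y$ null. Apply the functor $R$ to the colimit cocones that define $Y\wr G$ and $BG=*\wr G$. We obtain a coherent $G$-action on $V$ and a commutative square
\[
\begin{tikzcd}
V_{hG}\arrow{r}\arrow{d} & E\arrow{d}{Rp}\\
BG\arrow{r}{\varphi} & (RBG)_0,
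\end{tikzcd}
\]
where the bottom map is $\varphi$ by the naturality of $\tau$. An element of $\pi_1(V_{hG})$ lying over $g\in G$ acts on $\pi_*V$ by the permutation $g$, up to the action of $\pi_1V$. Its image in $\pi_1E$ therefore has type $g$. Since $t=d\circ Rp$, this shows that $d\varphi=\id$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Consider the pullback $\cM\times_{h\cC}\cC$ along $\Phi\circ hT$. The fibre of a mapping space of this pullback over a map $f$ in $\cM$ is the component of $\Phi(Tf)$, which is contractible by Corollary~\ref{cor:transport}(i). So the projection to $\cM$ is an equivalence, and we obtain a functor $T'\colon\cM\to\cC$ that lifts $\Phi\circ hT$.

For each $m$, choose a map $e'_m\colon T'm\to\Phi(qm)$ in $\cC$ representing $\Phi(e_m)$. It is an epimorphism by Corollary~\ref{cor:transport}(ii). Let $\mathcal{E}$ be the full subcategory spanned by the pairs $(m,e'_m)$ in the pullback $\cM\times_{\cC}\Fun(\Delta^1,\cC)$ of $T'$ and the source functor. The fibre of a mapping space of $\mathcal{E}$ over $f\colon m\to m'$ is the space of extensions of $e'_{m'}\circ T'f$ along $e'_m$. This space is empty or contractible, and $\Phi(qf)$ provides a point of it. So $\mathcal{E}\to\cM$ is an equivalence, and taking targets gives a functor $q'\colon\cM\to\cC$. As $e'_m$ is an epimorphism in $h\cC$, the class of $q'f$ must be $\Phi(qf)$. Thus $hq'\cong\Phi\circ hq$.

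It follows that $q'$ inverts every map that $q$ inverts, and so $q'\simeq\widetilde\Phi\circ q$ for some $\widetilde\Phi\colon\cD\to\cC$. Since $hq\colon\cM\to h\cD$ is a localization of ordinary categories, we have $h\widetilde\Phi\cong\Phi$. By Lemma~\ref{lem:ff}, $\widetilde\Phi$ is an equivalence.
\end{proof}

\section{Strict Presentations}\label{sec:pres}

In this section we construct strict presentations for the $\infty$-categories in Theorem~\ref{thm:main}. For presheaves the strict objects are diagrams of aspherical spaces. In the other two cases they are Grothendieck constructions.

\begin{proposition}\label{prop:psh}
If $\mathbf{C}$ is a small ordinary category, then $\Fun(\mathbf{C},\cS)$ has a strict presentation.
\end{proposition}
\begin{proof}
Take $\cM=\Fun(\mathbf{C},\sSet)$, and let $q$ be objectwise realization. This is a localization by \cite[Proposition 4.2.4.4]{HTT}. Define $T$ and $e$ by applying Proposition~\ref{prop:KT} objectwise. Objectwise epimorphisms are epimorphisms, which gives (2). The space $\Map(TX,TX')$ is a limit, over the maps $c\to c'$ in $\mathbf{C}$, of the spaces $\Map(TX(c),TX'(c'))$. For $f\colon X\to X'$, the image of $Tf$ in each of these is $T$ applied to a simplicial map, and so lies in a contractible component. The limit of these components is contractible, which gives (3).
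\end{proof}

Recall that an ordinary category is \emph{gaunt} if all its isomorphisms are identities. The gaunt categories are the $0$-truncated objects of $\Cat_\infty$. Given a functor $\delta\colon I\to\Fun(\cO,\Cat_\infty)$, we write $\int_I\delta$ for the functor that takes $O$ to the total $\infty$-category of the cocartesian fibration classified by $\delta(-)(O)$.

\begin{proposition}\label{prop:groth}
Let $\cD\subseteq\Fun(\cO,\Cat_\infty)$ be an accessible reflective subcategory, and let $\cJ\subseteq\cD$ be a small dense full subcategory whose objects take gaunt values. Suppose that $\int_I\delta$ lies in $\cD$ for every small gaunt category $I$ and every functor $\delta\colon I\to\cJ$. Then $\cD$ has a strict presentation.
\end{proposition}
\begin{proof}
The objects of $\cJ$ are $0$-truncated, so $\cJ$ is an ordinary category. By density, $\cD$ is an accessible localization of $\Fun(\cJ^{\op},\cS)$. It is therefore presented by a Bousfield localization of $\cM:=\Fun(\cJ^{\op},\sSet)$, and the resulting functor $q\colon\cM\to\cD$ satisfies (1).

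Regard $X\in\cM$ as a presheaf of sets on $\cJ\times\simp$. Let $I_X$ be the category of simplices of the nerve of its category of elements. This is a gaunt category that depends functorially on $X$. Let $\delta_X\colon I_X\to\cJ$ be the last vertex functor followed by the projection. The last vertex functor is cofinal, and $X$ is the homotopy colimit of the representables over its category of elements. So $qX$ is naturally the colimit of $\delta_X$ in $\cD$.

Put $TX:=\int_{I_X}\delta_X$. It lies in $\cD$ by assumption, and it takes gaunt values. All mapping spaces into it are therefore discrete, which gives (3). The colimit of a diagram in $\Cat_\infty$ is the localization of its Grothendieck construction at the cocartesian edges \cite[Corollary 3.3.4.3]{HTT}. The localization map is the canonical map from the oplax colimit to the colimit \cite{GHN}, and so is natural in the diagram and in its indexing category. We thus have a natural map from $TX$ to the colimit of $\delta_X$ in $\Fun(\cO,\Cat_\infty)$. It is objectwise a localization, and hence an epimorphism. Applying the reflection onto $\cD$ gives a natural epimorphism $e\colon TX\to qX$.
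\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All the $\infty$-categories in question are closed subcategories by Examples~\ref{ex:closed}. By Theorem~\ref{thm:lift} it suffices to find strict presentations. For (i) we have Proposition~\ref{prop:psh}.

For (ii), recall that in an $n$-fold complete Segal space $X$ all the Segal spaces $X_{\bullet,k_2,\dots,k_n}$ are complete \cite[\S2]{JFS}. So $\Cat_{(\infty,n)}$ is an accessible reflective subcategory of $\Fun(\simp^{n-1,\op},\Cat_\infty)$. It contains the nerves of the gaunt strict $n$-categories, that is, of those whose invertible cells are all identities, and among these $\bTheta_n$ is dense \cite{BSP}. Let $I$ be gaunt and let $\delta\colon I\to\bTheta_n$ be a functor. Then $\int_I\delta$ is the nerve of the strict $n$-category whose objects are the pairs $(j,x)$ with $j\in I$ and $x\in\delta(j)$, and whose $(n-1)$-categories of morphisms are
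\[ \mathrm{Hom}\bigl((j,x),(j',x')\bigr)=\coprod_{f\colon j\to j'}\mathrm{Hom}_{\delta(j')}\bigl(\delta(f)x,x'\bigr). \]
This $n$-category is gaunt, so Proposition~\ref{prop:groth} applies with $\cJ=\bTheta_n$.

For (iii), let $\cJ$ consist of the functors $\Map_{\cO}(O,-)\times[m]$. They take gaunt values, since $\cO$ is an ordinary category. They are Segal objects: the first factor is one by assumption, and constant functors are Segal because $\cO$ is contractible. They are dense, being the representable objects of $\Fun(\cO\times\simp^{\op},\cS)$. The Grothendieck construction $\Fun(I,\Cat_\infty)\to\Cat_{\infty/I}$ preserves limits, and the forgetful functor $\Cat_{\infty/I}\to\Cat_\infty$ preserves weakly contractible limits. So $\int_I\delta$ is again a Segal object, and Proposition~\ref{prop:groth} applies.
\end{proof}

We conclude with two consequences that can be stated without reference to $\infty$-categories other than through their homotopy categories.

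\begin{corollary}\label{cor:aut}
Every self-equivalence of $h\cS$ is isomorphic to the identity. Every self-equivalence of $h\Cat_{(\infty,n)}$ is isomorphic to one of the $2^n$ functors that reverse the cells in a chosen set of dimensions.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, a self-equivalence lifts to one of the $\infty$-category. A self-equivalence of $\cS$ preserves colimits and the point, and so is the identity. The space of self-equivalences of $\Cat_{(\infty,n)}$ is the group $(\mathbb{Z}/2)^n$ of such reversals \cite{Toen,BSP}.
\end{proof}

\begin{corollary}\label{cor:model}
Let $\mathbf{M}$ be a combinatorial model category whose homotopy category is equivalent, as a category, to that of simplicial sets. Then $\mathbf{M}$ is connected to $\sSet$ by a zigzag of Quillen equivalences. The same holds with $\sSet$ replaced by any combinatorial model category that presents one of the $\infty$-categories in Theorem~\ref{thm:main}.
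\end{corollary}
\begin{proof}
The underlying $\infty$-category of $\mathbf{M}$ is presentable, so Theorem~\ref{thm:main} applies to it. Combinatorial model categories with equivalent underlying $\infty$-categories are connected by Quillen equivalences, by \cite{Dugger} and \cite[Remark A.3.7.7]{HTT}.
\end{proof}

\begin{thebibliography}{BDH80}

\bibitem[AC23]{AC} K.~Arlin and J.~D. Christensen, \emph{Detecting isomorphisms in the homotopy category}, Algebr. Geom. Topol. \textbf{23} (2023).

\bibitem[BK12]{BK} C.~Barwick and D.~M. Kan, \emph{Relative categories: another model for the homotopy theory of homotopy theories}, Indag. Math. \textbf{23} (2012), 42--68.

\bibitem[BSP21]{BSP} C.~Barwick and C.~Schommer-Pries, \emph{On the unicity of the theory of higher categories}, J. Amer. Math. Soc. \textbf{34} (2021), 1011--1058.

\bibitem[BDH80]{BDH} G.~Baumslag, E.~Dyer and A.~Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra \textbf{16} (1980), 1--47.

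\bibitem[CH21]{CH} H.~Chu and R.~Haugseng, \emph{Homotopy-coherent algebra via Segal conditions}, Adv. Math. \textbf{385} (2021), 107733.

\bibitem[Dug01]{Dugger} D.~Dugger, \emph{Combinatorial model categories have presentations}, Adv. Math. \textbf{164} (2001), 177--201.

\bibitem[GHN17]{GHN} D.~Gepner, R.~Haugseng and T.~Nikolaus, \emph{Lax colimits and free fibrations in $\infty$-categories}, Doc. Math. \textbf{22} (2017), 1225--1266.

\bibitem[HM83]{dlHM} P.~de~la Harpe and D.~McDuff, \emph{Acyclic groups of automorphisms}, Comment. Math. Helv. \textbf{58} (1983), 48--71.

\bibitem[Hat02]{Hatcher} A.~Hatcher, \emph{Algebraic topology}, Cambridge University Press, 2002.

\bibitem[HH79]{HH} J.-C. Hausmann and D.~Husemoller, \emph{Acyclic maps}, Enseign. Math. \textbf{25} (1979), 53--75.

\bibitem[Hov99]{Hovey} M.~Hovey, \emph{Model categories}, Mathematical Surveys and Monographs 63, American Mathematical Society, 1999.

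\bibitem[JFS17]{JFS} T.~Johnson-Freyd and C.~Scheimbauer, \emph{(Op)lax natural transformations, twisted quantum field theories, and ``even higher'' Morita categories}, Adv. Math. \textbf{307} (2017), 147--223.

\bibitem[KT76]{KT} D.~M. Kan and W.~P. Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology \textbf{15} (1976), 253--258.

\bibitem[Lur09]{HTT} J.~Lurie, \emph{Higher topos theory}, Annals of Mathematics Studies 170, Princeton University Press, 2009.

\bibitem[Mau81]{Maunder} C.~R.~F. Maunder, \emph{A short proof of a theorem of Kan and Thurston}, Bull. London Math. Soc. \textbf{13} (1981), 325--327.

\bibitem[Pat16]{Patchkoria} I.~Patchkoria, \emph{Rigidity in equivariant stable homotopy theory}, Algebr. Geom. Topol. \textbf{16} (2016), 2159--2227.

\bibitem[Pst21]{Pstragowski} P.~Pstr\k{a}gowski, \emph{Chromatic homotopy theory is algebraic when $p>n^2+n+1$}, Adv. Math. \textbf{391} (2021), 107958.

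\bibitem[Rap19]{Raptis} G.~Raptis, \emph{Some characterizations of acyclic maps}, J. Homotopy Relat. Struct. \textbf{14} (2019), 773--785.

\bibitem[Roi07]{Roitzheim} C.~Roitzheim, \emph{Rigidity and exotic models for the $K$-local stable homotopy category}, Geom. Topol. \textbf{11} (2007), 1855--1886.

\bibitem[Sch07]{Schwede} S.~Schwede, \emph{The stable homotopy category is rigid}, Ann. of Math. \textbf{166} (2007), 837--863.

\bibitem[Tho79]{Thomason} R.~W. Thomason, \emph{Homotopy colimits in the category of small categories}, Math. Proc. Cambridge Philos. Soc. \textbf{85} (1979), 91--109.

\bibitem[To\"e05]{Toen} B.~To\"en, \emph{Vers une axiomatisation de la th\'eorie des cat\'egories sup\'erieures}, K-Theory \textbf{34} (2005), 233--263.

\end{thebibliography}

\end{document}
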